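\documentclass[10pt]{scrartcl}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\co}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sL}{\mathscr L}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\MS}{MS}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
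\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\val}{val}
\numberwithin{equation}{section}

\begin{document}
\title{A note on the linear relations among $p$-adic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all linear differential relations, with analytic coefficients and on
an arbitrarily small disc, among the values of finite slope overconvergent
eigensymbols of all weights and all tame levels. These values include the $p$-adic
$L$-functions on the eigencurve. Modulo boundary symbols, the only relation that is
not formal is the one between a critical point and its companion. As an
application, we show that Ding's two-variable $p$-adic $L$-function around a
critical point is a unit multiple of Bella\"iche's.
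\end{abstract}

\tableofcontents

\section{Introduction}
Let $p$ be a prime, $N$ an integer prime to $p$, and $f$ a cuspidal newform of level
$\Gamma_1(N)$ and weight $k+2\geq 2$, with coefficients in a finite extension $E$ of
$\Q_p$. Fix a root $\alpha$ of the Hecke polynomial of $f$ at $p$, and write
$f_\alpha$ for the corresponding refinement. For each sign, the $p$-adic
$L$-function of $f_\alpha$ is a distribution on $\Z_p^\times$, or equivalently an
analytic function on the weight space $\cW$. It is obtained by evaluating an
overconvergent eigensymbol on the path $\{0,\infty\}$. There are two cases.
\begin{itemize}
\item If $f_\alpha$ is not critical, the distribution interpolates complex
$L$-values. One can then study it with archimedean tools such as Rohrlich's theorem
\cite{Roh}.
\item If $f_\alpha$ is critical (also called $\theta$-critical), the distribution
kills all locally polynomial functions of degree $\leq k$. It is the $(k+1)$-st
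derivative of the distribution of a companion point of negative weight, and it
interpolates nothing.
\end{itemize}
In the second case there are constructions by Bella\"iche \cite{Bel}, by Ding
\cite{Ding} from completed cohomology, and from Kato's Euler system (see \cite{LLZ},
\cite{BB}). Ding asks whether his distribution can be zero
\cite[Rem.~4.8]{Ding}, and his comparison with Bella\"iche's is conditional on this
point \cite[\S~4.2.1]{Ding}. The same question for Bella\"iche's distribution is
left open in the introduction of \cite{BB}. (The CM case is announced, without
proof, in the preprint version of \cite{Bel}.)

The vanishing of one distribution is the simplest possible linear relation among
$p$-adic $L$-functions. In this note we find all the linear relations. We allow
differential operators with analytic coefficients, we only ask that the relation
hold on some disc, and we allow all paths between cusps, all tame levels and all
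weights, classical or not.

For a continuous character $\delta:\Q_p^\times\to E^\times$, let $\MS(\delta)$ be the
space of modular symbols for congruence subgroups of $\SL_2(\Z[1/p])$ with values in
the dual of the locally analytic principal series of $\delta$ (\S~\ref{sec:symbols}).
Every finite slope overconvergent eigensymbol lies in one of these spaces, and
$\delta$ records its weight and the square of its $U_p$-eigenvalue. A symbol $\Phi$
and a degree zero divisor $D$ on $\bP^1(\Q)$ give a distribution $\Phi(D)$ on $\Q_p$.
Three sources of relations among these distributions are evident.
\begin{itemize}
\item $\Phi(D)$ is bilinear in $\Phi$ and $D$. This accounts for the relations of
Manin and Hecke.
\item There are \emph{boundary symbols}, whose values have finite support.
\item If $\delta$ has weight $k\in\Z_{\geq0}$, then $\partial^{k+1}$ maps
$\MS(\delta^c)$ to $\MS(\delta)$, where $\delta^c(t)=\delta(t)t^{-2k-2}$. This is the
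relation between a critical point and its companion.
\end{itemize}
Call a family of symbols \emph{primitive} if, for each $\delta$, its members in
$\MS(\delta)$ are linearly independent modulo boundary symbols and modulo the image
of $\partial^{k+1}$. Our main result says that there are no further relations.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:A}
Let $(\Phi_a)$ be a primitive family of symbols, and $(D_i)$ a linearly independent
family of degree zero divisors. On every disc $U\subset\Q_p$, the distributions
$\Phi_a(D_i)$ are linearly independent over the ring of differential operators with
analytic coefficients on $U$.
\end{theorem}

For example, the $p$-adic $L$-functions of all refined cuspidal newforms, together
with all their translates and derivatives, are linearly independent over the
polynomials in the cyclotomic variable (Corollary \ref{cor:indep}). Criticality
can also be read off from the germ of the distribution at any one point (Corollary
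\ref{cor:crit}). For Ding's questions we obtain the following.

\begin{theorem}[Theorem \ref{thm:comp}]\label{thm:B}
Suppose that $f_\alpha$ is critical, in the setting of \cite[\S~4.2.1]{Ding}. Near
the point $z_\alpha$ of the eigencurve attached to $f_\alpha$, the two-variable
$p$-adic $L$-functions of Ding and of Bella\"iche differ by a unit on the
eigencurve. Their specializations at $z_\alpha$ are non-zero on every disc in
$\Z_p^\times$.
\end{theorem}

We do \emph{not} prove that a critical $p$-adic $L$-function is non-zero on every
connected component of $\cW$ when $p\geq5$. Remark \ref{rem:limit} explains why the
method stops there.

The proof of Theorem \ref{thm:A} uses no complex $L$-function. Take a rational
point $x\in U$ and break every path at $x$. The distribution $\Phi\{r,x\}$ is
invariant under a hyperbolic element of $\SL_2(\Z[1/p])$ with fixed points $r$ and
$x$. It is therefore exactly self-similar near $x$, in a coordinate that depends on
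$r$. Magnifying a relation around $x$ gives an asymptotic expansion which separates
the different $r$. We deduce a relation that holds for all paths with end points in
$U$. A minimal such relation is given by $\SL_2$-equivariant differential operators,
and these are easily listed.

The closest earlier result is that of He and Yan \cite{HY}. Using the congruence
subgroup property, they determine the residues of weight two modular symbols at the
cusps $u/p^n$, with $u$ in a given disc, and they deduce the vanishing of
$\mu$-invariants for $p=2,3$. Our Proposition \ref{prop:support}, which is the part
of the argument that Theorem \ref{thm:B} needs, is a counterpart of their theorem
for overconvergent symbols. The use of $p$-units in the stabilizer of two cusps is
borrowed from work on the generation of congruence subgroups, such as \cite{Vas}.
Breaking a path at a rational point also underlies the reciprocity laws for
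additive twists (see \cite{Nor}). For Kubota--Leopoldt functions, the linear
independence theorems of Sinnott \cite{Sin} and Angl\`es--Ranieri \cite{AR} hold
modulo $p$ and on each component of $\cW$. They rest on the rationality of the Amice
transform, which is not available for cusp forms.

Section \ref{sec:2} sets up distributions and modular symbols. The main theorem is
proved in \S~\ref{sec:3}. In \S~\ref{sec:constr} we place the constructions of
Stevens and of Emerton in this framework, and \S~\ref{sec:prop} contains the
applications.

\subsection{Notations}
The field $E$ is a finite extension of $\Q_p$, enlarged when necessary, and
$\val_p(p)=1$. A continuous character $\delta$ of $\Q_p^\times$ or $\Z_p^\times$ is
locally analytic, and its weight is $\wt(\delta):=\delta'(1)$. A \emph{disc} is a set
$U=u+p^n\Z_p\subset\Q_p$. We write $\co(U)$ for the Tate algebra
$E\langle (z-u)/p^n\rangle$, viewed as a ring of functions on $U$. It is a principal
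ideal domain, and its non-zero elements have finitely many zeros. We put
$\Diff(U):=\co(U)[\partial]$, with $\partial h=h\partial+h'$. For
$g=\mat abcd\in\SL_2(\Q_p)$ we put $j_g(z):=cz+d$. Finally, $\Delta_0$ is the
$E$-vector space of degree zero divisors on $\bP^1(\Q)$, and $\{r,s\}:=[s]-[r]$.

\section{Modular symbols}\label{sec:2}
\subsection{Distributions}
For $X\subset\Q_p$ open, let $\cD(X)$ be the continuous dual of the space of compactly
supported locally analytic functions $X\to E$. These spaces form a sheaf.
Differential operators act by
\[
(h\mu)(F)=\mu(hF),\qquad (\partial\mu)(F)=-\mu(F').
\]
A locally analytic isomorphism $g$ acts by $(g_*\mu)(F)=\mu(F\circ g)$. We write
$[u]_*$ for the push-forward by $z\mapsto uz$, and $\tau_c$ for the push-forward by
$z\mapsto z+c$. For $g\in\SL_2(\Q_p)$ the chain rule gives, away from the pole of $g$,
the identities of operators
\begin{equation}\label{eq:chain}
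g_*^{-1}\,h\,g_*=h\circ g,\qquad g_*^{-1}\,\partial\, g_*=\partial\, j_g^2 .
\end{equation}
We call a distribution \emph{negligible} if its support is nowhere dense. On a disc
$U$ the negligible distributions form a $\Diff(U)$-submodule of $\cD(U)$. We denote
the quotient by $\overline{\cD}(U)$.

\begin{lemma}\label{lem:tf}
Let $U$ be a disc.

(1) The operator $\partial$ is injective on $\cD(U)$.

(2) The $\Diff(U)$-module $\overline{\cD}(U)$ is torsion-free.
\end{lemma}
\begin{proof}
Let $0\neq P\in\Diff(U)$ and $\mu\in\cD(U)$. Let $Y\subset U$ be a disc on which
$P\mu=0$ and on which the leading coefficient of $P$ has no zero. Let $P^t$ be the
transpose of $P$. By the $p$-adic Cauchy theorem (see \cite{DGS}), for $F$ locally
analytic on $Y$ the equation $P^tG=F$ has an analytic solution near each point of
$Y$. It therefore has a locally analytic solution on $Y$, and
$\mu(F)=(P\mu)(G)=0$. Thus $\mu|_Y=0$, which gives both assertions.
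\end{proof}

Let $K=\Frac\co(U)$. By the lemma, $\overline{\cD}(U)$ embeds in
$K\otimes_{\co(U)}\overline{\cD}(U)$, and the latter is a torsion-free
$K[\partial]$-module. The ring $K[\partial]$ is left and right Euclidean, so its
finitely generated torsion-free modules are free \cite[Ch.~3]{Jac}.

\subsection{Symbols with values in principal series}\label{sec:symbols}
Let $\delta:\Q_p^\times\to E^\times$ be a continuous character. Let $I_\delta$ be the
space of locally analytic functions $F$ on the non-zero column vectors of $\Q_p^2$
such that $F(tv)=\delta(t)F(v)$. The group $\SL_2(\Q_p)$ acts by
$(gF)(v)=F(g^{-1}v)$. The continuous dual $\cD_\delta$ of $I_\delta$ is the space of
global sections of a sheaf on $\bP^1(\Q_p)$. We identify this sheaf with $\cD$ over
$\Q_p$ by means of $F\mapsto F\binom z1$. Away from $\infty$ and $g\infty$, the action
is then
\begin{equation}\label{eq:action}
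g\cdot\mu=g_*\big(\delta(j_g)\,\mu\big).
\end{equation}

For $M$ prime to $p$, let $\Gamma(M)$ be the kernel of
$\SL_2(\Z[1/p])\to\SL_2(\Z/M)$. It is dense in $\SL_2(\Q_p)$, since it contains dense
subgroups of the upper and the lower unipotent groups. We put
\[
\MS(\delta):=\bigcup_{p\nmid M}\Hom_{\Gamma(M)}(\Delta_0,\cD_\delta).
\]
The group $\SL_2(\Q)$ acts on $\MS(\delta)$ by $(g\Phi)(D)=g\cdot\Phi(g^{-1}D)$.

For $x\in\Q$ and $r\in\bP^1(\Q)\setminus\{x\}$, put
\[
g_x:=\mat{0}{-1}{1}{-x},\qquad c_r:=g_x(r)\in\Q,\qquad
g_{x,r}:=\mat{1}{-c_r}{0}{1}g_x .
\]
For fixed $x$, the map $r\mapsto c_r$ is injective. The matrix $g_{x,r}$ sends $r$ to
$0$ and $x$ to $\infty$, and we use the letter $y$ for the coordinate on its target.
Put $u_r(z):=(z-r)/(x-r)$ if $r\neq\infty$, and $u_\infty:=1$. Then
\begin{equation}\label{eq:u}
-(z-x)\,g_{x,r}(z)=u_r(z).
\end{equation}

\begin{lemma}\label{lem:hom}
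Let $\Phi\in\MS(\delta)$. Let $\nu^0$ be the restriction of $g_{x,r}\cdot\Phi\{r,x\}$
to $\Q_p^\times$, and let $\nu:=\delta(-y)\nu^0$. If $n\geq1$ is sufficiently divisible
and $q=p^{2n}$, then
\[
[q]_*\nu^0=\delta(p)^n\nu^0,\qquad [q]_*\nu=\delta(p)^{-n}\nu .
\]
On $\Q_p\setminus\{x,r\}$ we have $\delta(u_r)\,\Phi\{r,x\}=(g_{x,r})_*^{-1}\nu$.
\end{lemma}
\begin{proof}
The distribution $\nu^0$ is the restriction of $(g_{x,r}\Phi)\{0,\infty\}$, and
$g_{x,r}\Phi$ is equivariant for some $\Gamma(M)$. If $p^n\equiv1\pmod M$, this group
contains $\diag(p^n,p^{-n})$, which fixes $0$ and $\infty$. Now \eqref{eq:action}
gives the first formula, and the second follows from it. The last assertion follows
from \eqref{eq:action} and \eqref{eq:u}, since $j_{g_{x,r}}=z-x$.
\end{proof}

We say that $\Phi$ is a \emph{boundary symbol} if all its values have finite support.
These symbols form a subspace $\BS(\delta)$ of $\MS(\delta)$, stable under
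$\SL_2(\Q)$.

\begin{lemma}\label{lem:bdry}
(1) A $\Gamma(M)$-equivariant boundary symbol has the form
$\Phi\{r,s\}=\epsilon_s-\epsilon_r$, for a $\Gamma(M)$-equivariant map
$s\mapsto\epsilon_s\in\cD_\delta$.

(2) If $\BS(\delta)\neq0$, then $\delta(p)^n\in p^{\Z}$ for some $n\geq1$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:hom}, a finite support of $\Phi\{r,s\}$ must lie in the set of the
two end points. The component $\epsilon_s$ of $\Phi\{r,s\}$ at $s$ is then independent
of $r\neq s$, and (1) follows. If $\Phi\neq0$, we may translate it by $\SL_2(\Q)$ so
that $\epsilon_0\neq0$. As in Lemma \ref{lem:hom}, we have
$[q]_*\epsilon_0=\delta(p)^n\epsilon_0$. Some moment $\epsilon_0(z^i)$ is non-zero, and
hence $\delta(p)^n=q^i$.
\end{proof}

Suppose that $k=\wt(\delta)\in\Z_{\geq0}$, and put $\delta^c(t):=\delta(t)t^{-2k-2}$.
By Bol's identity, the $(k+1)$-st derivative extends to an equivariant map
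$I_\delta\to I_{\delta^c}$ (see \cite[\S~6]{ST}). Dually, we get a map
\[
\partial^{k+1}:\MS(\delta^c)\longrightarrow\MS(\delta).
\]

\begin{definition}\label{def:prim}
Put $\MS(\delta)^{\mathrm{deg}}:=\BS(\delta)+\partial^{k+1}\MS(\delta^c)$ if
$k=\wt(\delta)\in\Z_{\geq0}$, and $\MS(\delta)^{\mathrm{deg}}:=\BS(\delta)$ otherwise.
A family $\Phi_a\in\MS(\delta_a)$, $a\in A$, is \emph{primitive} if for every $\delta$
the symbols $\Phi_a$ with $\delta_a=\delta$ are linearly independent in
$\MS(\delta)/\MS(\delta)^{\mathrm{deg}}$.
\end{definition}

\section{Relations}\label{sec:3}
We begin with a local statement, which separates self-similar distributions with
different centres. Let $q>1$ be a power of $p$ and $B$ a finite set. For each
$b\in B$, suppose given
\begin{itemize}
\item a point $c_b\in\Q_p$;
\item a distribution $\nu_b\in\cD(\Q_p^\times)$ and $\lambda_b\in E^\times$ with
$[q]_*\nu_b=\lambda_b\nu_b$;
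\item a Laurent series $h_b=\sum_{l\geq l_0}h_{b,l}\,y^{-l}$ over $E$, convergent for
large $|y|$.
\end{itemize}
For $c\in\Q_p$ and $\lambda\in E^\times$, define the finite sum
\[
\eta_{c,\lambda}:=\sum_{\substack{(b,l):\ c_b=c\\ \lambda_bq^l=\lambda}}
h_{b,l}\,y^{-l}\,\nu_b\ \in\cD(\Q_p^\times).
\]
For fixed $\lambda$ we have $\eta_{c,\lambda q^{l}}=0$ when $l\ll0$.

\begin{proposition}\label{prop:key}
Suppose that $\sum_b\tau_{c_b}(h_b\nu_b)=0$ on a set of the form $|y|\geq R$.

(1) For every $\lambda\in E^\times$ we have, on $\Q_p^\times$,
\begin{equation}\label{eq:exp}
\sum_{c}\sum_{i\geq0}\frac{(-c)^i}{i!}\,\partial^i\eta_{c,\lambda q^{-i}}=0 .
\end{equation}

(2) Every $\eta_{c,\lambda}$ is negligible.
\end{proposition}
\begin{proof}
(1) It is enough to test \eqref{eq:exp} on a function $F\in\co(Y)$, extended by zero,
where $Y\subset\Q_p^\times$ is a disc. Let $\beta_\lambda$ be the value of the left hand
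side on $F$. For large $m$, the disc $q^{-m}Y$ lies in the region where the relation
holds, and $Y+q^mc_b=Y$ for all $b$. We have
\[
[q^m]_*\,\tau_c=\tau_{q^mc}\,[q^m]_*,\qquad
[q^m]_*(y^{-l}\nu_b)=(\lambda_bq^l)^m\,y^{-l}\nu_b .
\]
Apply $[q^m]_*$ to the relation, evaluate on $F$, and expand $F(y+q^mc_b)$ by Taylor's
formula. This gives
\[
\sum_{b}\ \sum_{l\geq l_0}\ \sum_{i\geq0}\,(\lambda_bq^{l+i})^m\,h_{b,l}\,c_b^{\,i}\,
\nu_b\big(y^{-l}F^{(i)}/i!\big)=0 .
\]
The family of terms is summable once $m$ is at least some $m_0$. Indeed, $\nu_b$ is
bounded on the Banach algebra $\co(Y)$, and the sequences $q^{ml}h_{b,l}y^{-l}$ and
$(q^mc_b)^iF^{(i)}/i!$ tend to zero in $\co(Y)$. Collecting terms, we get
\[
\sum_\lambda\beta_\lambda\lambda^m=0\qquad(m\geq m_0).
\]
Here $\lambda$ runs through a finite union of geometric sequences tending to $0$, and
the numbers $\beta_\lambda\lambda^{m_0}$ are bounded.

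Suppose that some $\beta_\lambda$ is non-zero. Among such $\lambda$, let
$\lambda^{(1)},\dots,\lambda^{(e)}$ be those of largest absolute value $\rho$. Then
$\sum_i\beta_{\lambda^{(i)}}(\lambda^{(i)})^m=o(\rho^m)$. Apply to this sequence the
operator $\prod_{i>1}(S-\lambda^{(i)})$, where $S$ is the shift $m\mapsto m+1$. We find
that a non-zero multiple of $(\lambda^{(1)})^m$ is $o(\rho^m)$, which is absurd.

(2) Fix a disc $Y\subset\Q_p^\times$ and put $K=\Frac\co(Y)$. The $\nu_b$ generate a
free $K[\partial]$-submodule $H$ of $K\otimes\overline{\cD}(Y)$. It suffices to show
that every $K[\partial]$-linear form $\ell:H\to K[\partial]$ kills all the
$\eta_{c,\lambda}$. Since $\eta_{c,\lambda}$ is a $K$-linear combination of the $\nu_b$,
the order of $\ell(\eta_{c,\lambda})$ is bounded independently of $\lambda$.

Define an $E$-linear bijection $\sigma:K[\partial]\to K[\xi]$ by
$\sigma(\sum\partial^ih_i)=\sum h_i\xi^i$. It satisfies $\sigma(\partial P)=\xi\sigma(P)$.
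Fix $\lambda$ and put
\[
G_c:=\sum_{l\in\Z}s^l\,\sigma\big(\ell(\eta_{c,\lambda q^l})\big).
\]
By the bound on the orders, $G_c$ is a \emph{polynomial} in $\xi$ over the field
$K((s))$. The identities \eqref{eq:exp} for the numbers $\lambda q^l$, $l\in\Z$, give
\[
\sum_c\exp(-cs\xi)\,G_c=0\qquad\text{in }K((s))[[\xi]].
\]
Over a field of characteristic zero, exponentials with distinct exponents are
linearly independent over the polynomials. So all the $G_c$ vanish, and
$\ell(\eta_{c,\lambda})=0$.
\end{proof}

\begin{proposition}\label{prop:support}
Let $\Phi\in\MS(\delta)$ and let $r\neq r'$ be in $\bP^1(\Q)$. If $\Phi\{r,r'\}$
vanishes on some disc $U$, then $\Phi$ is a boundary symbol.
\end{proposition}
\begin{proof}
We may assume that $r,r'\notin U$. Let $x\in U\cap\Q$. Then $\Phi\{r,x\}=\Phi\{r',x\}$
on $U$. Let $\nu^0$ and $\nu'^{\,0}$ be the distributions that Lemma \ref{lem:hom}
attaches to these two paths. For a suitable $q$, both are eigenvectors of $[q]_*$
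with the same eigenvalue $\lambda$. Acting by $g_x$, we get
$\tau_{c_r}\nu^0=\tau_{c_{r'}}\nu'^{\,0}$ for large $|y|$. The identity \eqref{eq:exp},
for $\lambda$ and for $\lambda q$, gives
\[
\nu^0=\nu'^{\,0},\qquad c_r\,\partial\nu^0=c_{r'}\,\partial\nu'^{\,0}.
\]
Since $c_r\neq c_{r'}$ and $\partial$ is injective, $\nu^0=0$. Thus $\Phi\{r,x\}$ has
finite support for every $x\in U\cap\Q$, and so does $\Phi\{x,x'\}$ for all
$x,x'\in U\cap\Q$.

Let $\Phi$ be equivariant for $\Gamma(M)$. By density, any two points of $\bP^1(\Q)$
can be moved into $U$ by a single element of $\Gamma(M)$. Hence all values of $\Phi$
have finite support.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Phi_a\in\MS(\delta_a)$, $a\in A$, be a finite primitive family. Let
$D_1,\dots,D_m\in\Delta_0$ be linearly independent, and let $U$ be a disc. If
$P_{a,i}\in\Diff(U)$ satisfy
\[
\sum_{a,i}P_{a,i}\,\Phi_a(D_i)=0\quad\text{on }U,
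\]
then all the $P_{a,i}$ are zero.
\end{theorem}
\begin{proof}
Suppose not. Write $D_i=\sum_{r\in S}n_{i,r}[r]$ with $S\subset\bP^1(\Q)$ finite, and put
$P_{a,r}:=\sum_in_{i,r}P_{a,i}$. These operators are not all zero, because the $D_i$
are independent. Since the $D_i$ have degree zero, we have for every $x\in\Q$
\begin{equation}\label{eq:broken}
\sum_{r\in S}\sum_{a\in A}P_{a,r}\,\Phi_a\{r,x\}=0\quad\text{on }U.
\end{equation}
We shrink $U$ so that it does not meet $S$, and so that $\delta_a(z-r)$ is a unit of
$\co(U)$ for all $a\in A$ and $r\in S\setminus\{\infty\}$.
\medskip

\emph{Step (a).} We show that for every $r\in S$ and every $x\in U\cap\Q$,
\begin{equation}\label{eq:split}
\sum_aP_{a,r}\,\Phi_a\{r,x\}\ \text{ is negligible on }U.
\end{equation}
Fix $x$. Let $\nu_{a,r}$ be the distribution $\nu$ attached to $\Phi_a\{r,x\}$ in Lemma
\ref{lem:hom}, and choose one $q$ that works for all $a$ and $r$. Put
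$\mu_{a,r}:=\delta_a(u_r)\Phi_a\{r,x\}$ and $w_r:=1/g_{x,r}(z)$. By \eqref{eq:u}, the
function $w_r$ is $z-x$ times a unit of $\co(U)$. By \eqref{eq:chain}, the operator
$y\partial$ corresponds under $g_{x,r}$ to
\[
\vartheta_r:=w_r^{-1}\,\partial\,(z-x)^2 .
\]
This operator has order one, and its leading coefficient is invertible in
$\co(U)[1/w_r]$. We can therefore write
\[
P_{a,r}\,\delta_a(u_r)^{-1}=\sum_{i=0}^{e}h_{a,r,i}\,\vartheta_r^{\,i},
\qquad h_{a,r,i}\in w_r^{l_0}\co(U),
\]
for some integers $e$ and $l_0$. Each $h_{a,r,i}$ has a Laurent expansion in $w_r$,
convergent near $x$.

Restrict \eqref{eq:broken} to a small punctured neighbourhood of $x$, and push it
forward by $g_x$. Since $(g_x)_*=\tau_{c_r}(g_{x,r})_*$, we obtain a relation as in
Proposition \ref{prop:key}, with
\[
b=(a,r,i),\qquad c_b=c_r,\qquad \nu_b=(y\partial)^i\nu_{a,r},
\]
and with $h_b$ the expansion of $h_{a,r,i}$ evaluated at $w_r=1/y$. Here $\nu_b$ is an
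eigenvector of $[q]_*$, because $y\partial$ commutes with $[q]_*$. We conclude that all
the $\eta_{c_r,\lambda}$ are negligible.

Now fix $r$. Let $\Lambda$ be the finite free $\co(U)$-module of tuples $(h_{a,i})$ with
entries in $w_r^{l_0}\co(U)$. Let $\Lambda'$ be the submodule of those for which
$\sum h_{a,i}\vartheta_r^{\,i}\mu_{a,r}$ is negligible on $U\setminus\{x\}$. The quotient
$\Lambda/\Lambda'$ is torsion-free, hence free. Consider the tuple
$h=(h_{a,r,i})_{a,i}$. As the $c_r$ are distinct, $\eta_{c_r,\lambda}$ involves only
monomials of the expansion of $h$. These monomials form a tuple
$h^{(\lambda)}\in\Lambda'$, and $h=\sum_\lambda h^{(\lambda)}$ in the $w_r$-adic topology.
The image of $h$ therefore lies in $\bigcap_nw_r^n(\Lambda/\Lambda')=0$. This proves
\eqref{eq:split}.
\medskip

\emph{Step (b).} We produce an equivariant relation. Put $K=\Frac\co(U)$. Let
$\cR\subset K[\partial]^A$ be the left submodule of tuples $(P_a)$ such that
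\[
\sum_aP_a\,\Phi_a\{x,x'\}=0\ \text{ in }K\otimes\overline{\cD}(U)
\qquad\text{for all }x,x'\in U\cap\Q .
\]
Subtracting \eqref{eq:split} for $x$ and for $x'$ shows that $(P_{a,r})_a\in\cR$ for
every $r$. So $\cR\neq0$.

Fix $x_0\in U$. Choose $0<\varepsilon<1$ so small that each $\delta_a(1+t)$ is given by a
convergent invertible power series on $|t|\leq\varepsilon$. Let $\Sigma$ be the set of
$\gamma\in\SL_2(\Q_p)$ such that $\gamma U\subset U$ and
$|j_\gamma(z)/j_\gamma(x_0)-1|\leq\varepsilon$ for all $z\in U$. It is an open set
containing the identity. For $\gamma\in\Sigma$ the functions $\delta_a(j_\gamma)$ are
units of $\co(U)$, and by \eqref{eq:chain} we can define
\[
\gamma^*(P_a)_a:=\big(\gamma_*^{-1}P_a\,\gamma_*\,\delta_a(j_\gamma)\big)_a\in K[\partial]^A .
\]
Let all the $\Phi_a$ be equivariant for $\Gamma(M)$, and let
$\gamma\in\Sigma\cap\Gamma(M)$. On $\gamma U$ we have
\[
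\Phi_a\{\gamma x,\gamma x'\}=\gamma_*\big(\delta_a(j_\gamma)\Phi_a\{x,x'\}\big),
\]
and $\gamma x,\gamma x'$ lie in $U\cap\Q$. It follows that $\gamma^*\cR\subset\cR$.

Choose $0\neq P=(P_a)\in\cR$ with $n:=\max_a\mathrm{ord}(P_a)$ minimal. Subject to this,
choose it with as few components of order $n$ as possible. Normalize $P$ so that one
such component $P_{a_0}$ is monic, and put $\delta(t):=\delta_{a_0}(t)t^{2n}$. By
\eqref{eq:chain}, the element $\gamma^*P-\delta(j_\gamma)P$ of $\cR$ has order at most
$n$, and it has fewer components of order $n$ than $P$. It is therefore zero:
\begin{equation}\label{eq:equiv}
\gamma_*^{-1}P_a\,\gamma_*\,\delta_a(j_\gamma)=\delta(j_\gamma)\,P_a\qquad(a\in A).
\end{equation}
Away from their poles, the coefficients on both sides depend continuously on
$\gamma$. Since $\Gamma(M)$ is dense, \eqref{eq:equiv} holds for all $\gamma\in\Sigma$.
\medskip

\emph{Step (c).} We solve \eqref{eq:equiv}. Small translations lie in $\Sigma$, so each
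$P_a$ has constant coefficients. For $t\in\Z_p\setminus\{0\}$, the set $\Sigma$ contains
the homothety with centre $x_0$ and ratio $t^2$, with $j_\gamma=t^{-1}$. If $\partial^i$
occurs in $P_a$, then \eqref{eq:equiv} gives $\delta(t)=\delta_a(t)t^{2i}$ for these $t$,
hence for all $t\in\Q_p^\times$. So each non-zero $P_a$ is a monomial $b_a\partial^i$,
with $b_a\in E^\times$ and $\delta_a(t)=\delta(t)t^{-2i}$.

Suppose that $i\geq1$. Take $\gamma\in\Sigma$ with $j:=j_\gamma=cz+d$ and $c\neq0$. Then
\eqref{eq:equiv} reads
\[
(\partial j^2)^i\,\delta_a(j)=\delta(j)\,\partial^i .
\]
The coefficient of $\partial^{i-1}$ on the left is
\[
c\,j^{-1}\delta(j)\sum_{l=1}^i\big(\wt(\delta_a)+2l\big)
=c\,j^{-1}\delta(j)\cdot i\,\big(\wt(\delta_a)+i+1\big).
\]
It must vanish. Hence $k:=\wt(\delta)=i-1$ lies in $\Z_{\geq0}$, and $\delta_a=\delta^c$.

Put $b_a=0$ if $P_a=0$, and consider
\[
\Psi_0:=\sum_{\delta_a=\delta}b_a\Phi_a,\qquad
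\Psi_1:=\sum_{\delta_a=\delta^c}b_a\Phi_a,\qquad
\Psi:=\Psi_0+\partial^{k+1}\Psi_1\in\MS(\delta).
\]
The terms involving $\delta^c$ are omitted if $\wt(\delta)\notin\Z_{\geq0}$. As $P\in\cR$,
the distribution $\Psi\{x,x'\}$ is negligible on $U$ for $x\neq x'$ in $U\cap\Q$. In
particular it vanishes on some disc, and $\Psi$ is a boundary symbol by Proposition
\ref{prop:support}. Thus $\Psi_0\in\MS(\delta)^{\mathrm{deg}}$, and primitivity gives
$b_a=0$ whenever $\delta_a=\delta$. Now $\partial^{k+1}\Psi_1$ is a boundary symbol. By
Lemma \ref{lem:tf} (1), so is $\Psi_1$, and the remaining $b_a$ vanish too. This
contradicts $P\neq0$.
\end{proof}

\begin{remark}\label{rem:free}
For each $\delta$, lift a basis of $\MS(\delta)/\MS(\delta)^{\mathrm{deg}}$ to
$\MS(\delta)$, and let $(\Phi_a)$ be the union of these lifts. A character of the form
$\delta^c$ has negative weight. So, modulo boundary symbols, every symbol is a linear
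combination of symbols $\Phi_a$ and $\partial^{k+1}\Phi_a$. Let $(D_i)$ be a basis of
$\Delta_0$. The theorem then gives a complete presentation: modulo finitely supported
distributions, the values of all symbols generate a free $\Diff(U)$-module, with basis
$\Phi_a(D_i)$.
\end{remark}

\section{\texorpdfstring{$p$-adic $L$-functions}{p-adic L-functions}}
\subsection{Constructions}\label{sec:constr}
The two lemmas below translate the constructions of Stevens and of Emerton into the
language of \S~\ref{sec:symbols}. The extension to $\bP^1(\Q_p)$ in the first is a
standard device (compare \cite{Dar}).

Let $\kappa$ be a continuous character of $\Z_p^\times$. Integral matrices
$\sigma=\mat abcd$ with $p\nmid a$, $p\mid c$ and $\det\sigma\neq0$ act on $\cD(\Z_p)$ by
\[
(\mu|\sigma)(F)=\mu\Big(\kappa(a+cz)\,F\Big(\frac{b+dz}{a+cz}\Big)\Big).
\]
An \emph{overconvergent symbol} of weight $\kappa$ and tame level $N$ is a linear map
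$\phi:\Delta_0\to\cD(\Z_p)$ with $\phi(\sigma D)|\sigma=\phi(D)$ for all
$\sigma\in\Gamma_1(N)\cap\Gamma_0(p)$. Its $p$-adic $L$-function is the restriction of
$\phi\{0,\infty\}$ to $\Z_p^\times$.

\begin{lemma}\label{lem:stevens}
Suppose that $\phi$ is an eigenvector for the diamond operators, and for $U_p$ with
eigenvalue $\alpha\neq0$. Then there are a character $\delta$ extending $\kappa$, with
$\delta(p)/\alpha^2$ a root of unity, and a symbol $\Phi\in\MS(\delta)$ such that
$\Phi(D)|_{\Z_p}=[-1]_*\phi(D)$ for all $D$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the group of $\mat abcd\in\SL_2(\Z[1/p])$ with $N\mid c$. Let $\psi$ be
the character modulo $N$ such that $\phi(\sigma D)|\sigma=\psi(d)\phi(D)$ for
$\sigma\in\Gamma_0(Np)$. We view $\psi$ as a character of $\Gamma$ through the entry $d$.
Put $\delta(p):=\alpha^2\psi(p)^{-1}$ and $\phi':=[-1]_*\phi$. For $\gamma\in\Gamma$,
define a distribution on $\gamma\Z_p\subset\bP^1(\Q_p)$ by
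\[
\Phi_\gamma(D):=\psi(\gamma)\,\gamma\cdot\phi'(\gamma^{-1}D).
\]
For $\sigma\in\Gamma_0(Np)$ we have $[-1]_*(\mu|\sigma)=\sigma^{-1}\cdot[-1]_*\mu$, so that
$\Phi_\sigma=\Phi_1$. As $\Gamma_0(Np)$ is the stabilizer of $\Z_p$ in $\Gamma$, it follows
that $\Phi_\gamma$ depends only on the set $\gamma\Z_p$.

Put $\gamma_b:=\mat{p}{-b/p}{0}{1/p}$ for $0\leq b<p^2$. The equation
$U_p^2\phi=\alpha^2\phi$ becomes $\Phi_1=\sum_b\Phi_{\gamma_b}$. So $\Phi_\gamma$ restricts
to $\Phi_{\gamma\gamma_b}$ on $\gamma(-b+p^2\Z_p)$. The sets $\gamma\Z_p$ correspond to the
oriented edges of one parity in the Bruhat--Tits tree, and two rays towards the same
end eventually coincide. Hence, if a point lies in both $\gamma\Z_p$ and $\gamma'\Z_p$,
repeated subdivision of these two sets reaches a common neighbourhood of it. The
$\Phi_\gamma(D)$ therefore glue to an element $\Phi(D)\in\cD_\delta$. By construction,
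$\Phi$ is $\Gamma(N)$-equivariant.
\end{proof}

Let $K^p$ be the tame level of type $\Gamma_1(N)$, and $\widetilde H^1_c$ the completed
cohomology with compact support of tame level $K^p$ over $E$. Put
$\Gamma^+=\GL_2(\Q)^+\cap K^p$. For small $K_p$, the modular curve of level $K^pK_p$ is
$\Gamma^+\backslash(\mathfrak H\times\GL_2(\Q_p)/K_p)$, where $\mathfrak H$ is the upper
half plane. By \cite[Prop.~4.2]{AS}, its $H^1_c$ with coefficients in a ring $C$ is the
module of $\Gamma^+$-equivariant modular symbols with values in
$\Map(\GL_2(\Q_p)/K_p,C)$. Evaluating at $1\in\GL_2(\Q_p)$ and passing to the limit
gives Emerton's pairing \cite[Prop.~4.2]{Em05}
\[
\langle\ ,\ \rangle:\widetilde H^1_c\times\Delta_0\longrightarrow E .
\]
This description shows two things. We have
$\langle\gamma v,\gamma D\rangle=\langle v,D\rangle$ for $\gamma\in\Gamma^+$. If
$\langle gv,D\rangle=0$ for all $g\in\GL_2(\Q_p)$ and all $D$, then $v=0$.

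\begin{lemma}\label{lem:emerton}
Let $\chi$ be a continuous character of the diagonal torus, $\overline B$ the lower
triangular Borel subgroup, and
\[
\iota:\big(\Ind_{\overline B(\Q_p)}^{\GL_2(\Q_p)}\chi\big)^{\mathrm{an}}
\longrightarrow\widetilde H^1_c
\]
a non-zero continuous equivariant map. Put $\delta(t):=\chi(\diag(t,t^{-1}))$. Then
$\Phi_\iota(D):=\langle\iota(-),D\rangle$ defines a non-zero element of $\MS(\delta)$.

For $F$ locally analytic on $\Z_p^\times$, let $I(F)$ be the vector supported on
$\overline B(\Q_p)\mat{1}{\Z_p^\times}{0}{1}$ that takes the value $F(u)$ at
$\mat 1u01$. The distribution $F\mapsto\langle\iota(I(F)),\{0,\infty\}\rangle$ is the
restriction of $[-1]_*\Phi_\iota\{0,\infty\}$ to $\Z_p^\times$.
\end{lemma}
\begin{proof}
Send a vector $\varphi$ of the induced representation to the function
$g^{-1}\binom01\mapsto\varphi(g)$, for $g\in\SL_2(\Q_p)$. This is an
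$\SL_2(\Q_p)$-equivariant isomorphism onto $I_\delta$, and $\mat1u01$ corresponds to the
point $z=-u$. The first property of the pairing shows that $\Phi_\iota$ is
$\Gamma(N)$-equivariant. The image of $\iota$ is stable under $\GL_2(\Q_p)$, so the second
property shows that $\Phi_\iota\neq0$.
\end{proof}

\begin{lemma}\label{lem:weil}
Let $f_\alpha$ be a refinement of a cuspidal newform of weight $k+2\geq2$ and level prime
to $p$, with $\val_p(\alpha)=k+1$. If $\delta(p)/\alpha^2$ is a root of unity times a
power of $p$, then $\BS(\delta)=0$.
\end{lemma}
\begin{proof}
Otherwise Lemma \ref{lem:bdry} (2) gives $\alpha^{2n}=p^m$ with $n\geq1$. The $p$-adic
valuation gives $m=2n(k+1)$. By Deligne's theorem the complex absolute value of
$\alpha$ is $p^{(k+1)/2}$, so $m=n(k+1)$. This is a contradiction.
\end{proof}

\subsection{Properties}\label{sec:prop}
\subsubsection{Independence at classical points}
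Let $V_k$ be the dual of the space of polynomials of degree $\leq k$, and
$\rho:\cD(\Z_p)\to V_k$ the restriction map. We use the following facts from \cite{PS}
and \cite{Bel}. Let $\phi$ be a non-zero overconvergent symbol of weight $k$ with the
Hecke eigenvalues of $f_\alpha$.
\begin{itemize}
\item If $\rho(\phi)=0$, then $\val_p(\alpha)=k+1$ and $\phi=\partial^{k+1}\phi^c$. Here
$\phi^c$ is an eigensymbol of weight $-2-k$ with $U_p$-eigenvalue $\alpha/p^{k+1}$.
\item Under the hypotheses of \cite[Thm.~1]{Bel}, there is exactly one line of such
symbols for each sign, and $\rho(\phi)=0$ if and only if $f_\alpha$ is critical.
Bella\"iche's $p$-adic $L$-function of $f_\alpha$ is that of $\phi$.
\end{itemize}

For a distribution $\mu$ on $\Z_p^\times$ and the function $L(\chi)=\mu(\chi)$ on $\cW$,
put $(\nabla L)(\chi):=\mu(\chi\log)$. This is the derivative in the cyclotomic variable.

\begin{corollary}\label{cor:indep}
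Consider finitely many distinct triples $(f_i,\alpha_i,\pm_i)$, each consisting of a
cuspidal newform of weight $\geq2$ and level prime to $p$, a refinement, and a sign.
Let $\phi_i$ be a non-zero overconvergent eigensymbol for the $i$-th triple, and $L_i$
its $p$-adic $L$-function.

(1) On every disc $U\subset\Z_p^\times$, the distributions $L_i$ are linearly independent
over $\Diff(U)$.

(2) The functions
\[
\chi\longmapsto\wt(\chi)^m\,(\nabla^nL_i)(\chi\kappa)\qquad
\big(m,n\geq0,\ \kappa\in\cW(E),\ \text{all }i\big)
\]
on $\cW$ are linearly independent over $E$.
\end{corollary}
\begin{proof}
(1) If $\rho(\phi_i)\neq0$, let $\Phi_i$ be the symbol attached to $\phi_i$ by Lemma
\ref{lem:stevens}. Otherwise let $\Phi_i$ be the symbol attached to $\phi_i^c$. We claim
that $(\Phi_i)$ is primitive. The characters have weight $\geq0$ in the first case and
$\leq-2$ in the second, so the two cases can be treated separately.

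In the second case there are no boundary symbols, by Lemma \ref{lem:weil}. The
$\phi_i^c$ are independent because their Hecke eigenvalues or their signs differ.

In the first case, restrict to $\Z_p$, apply $[-1]_*$ and $\rho$, and take the class in
$H^1(\Gamma',V_k)$ for a small congruence subgroup $\Gamma'$ of $\SL_2(\Z)$. This kills
the image of $\partial^{k+1}$. By Lemma \ref{lem:bdry} (1) it also kills the boundary
symbols. The $\rho(\phi_i)$ are non-zero cuspidal eigensymbols with distinct eigenvalues
or signs, so their classes are independent by the Eichler--Shimura isomorphism. This
proves the claim.

Up to sign, $[-1]_*L_i$ is the restriction of $\Phi_i\{0,\infty\}$ or of one of its
derivatives. Since $\Diff(U)$ is a domain, (1) follows from Theorem \ref{thm:main}.

(2) The displayed function is the transform of the distribution
$(-\partial z)^m\,\kappa\log^n L_i$. A linear relation thus gives $\sum_iP_iL_i=0$, with
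$P_i=\sum c_{i,m,n,\kappa}(-\partial z)^m\kappa\log^n$. By (1), each $P_i$ vanishes on every
small disc. Hence $\sum_{n,\kappa}c_{i,m,n,\kappa}\,\kappa\log^n=0$ on $\Z_p^\times$ for all
$i$ and $m$. The functions $\kappa\log^n$ on $\Z_p^\times$ are linearly independent, so
all the coefficients vanish.
\end{proof}

\begin{corollary}\label{cor:crit}
Let $f_\alpha$ be a refined cuspidal newform as in \cite[Thm.~1]{Bel}, and let
$\Phi\in\MS(\delta)$ be attached to its eigensymbol of either sign. Let $U\subset\Z_p$ be
any disc. Then $f_\alpha$ is critical if and only if $\Phi\{0,\infty\}|_U$ lies in the
$\Diff(U)$-module generated by the values of the symbols in the spaces $\MS(\delta')$,
$\delta'\neq\delta$.
\end{corollary}
\begin{proof}
If $f_\alpha$ is critical, use $\phi=\partial^{k+1}\phi^c$. Otherwise
$\Phi\notin\MS(\delta)^{\mathrm{deg}}$, by the previous proof. We can then take
$\Phi\{0,\infty\}$ as one of the basis elements in Remark \ref{rem:free}. Since
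$\wt(\delta)\geq0$, the character $\delta$ is not of the form $(\delta')^c$. So this basis
element does not occur in any value of a symbol with $\delta'\neq\delta$.
\end{proof}

\subsubsection{Comparison of the two-variable functions}
We now adopt the setting of \cite[\S~4.2.1]{Ding}. Thus $N>1$, the residual
representation of $f$ is absolutely irreducible, and $f_\alpha$ is critical. We assume
that the hypotheses of \cite{Bel} hold. Let $L^\pm$ be Ding's two-variable function and
$\sL^\pm$ be Bella\"iche's. They lie in $\co(\cV\times\cW)$, for a reduced affinoid
neighbourhood $\cV$ of $z_\alpha$ in the eigencurve. We need three facts.
\begin{itemize}
\item The classical points $z'$ of non-critical slope are Zariski-dense in $\cV$. At each
of them, $L^\pm(z',-)$ and $\sL^\pm(z',-)$ are proportional \cite[\S~4.2.1]{Ding}.
\item $\sL^\pm(z_\alpha,-)$ is the $p$-adic $L$-function of a non-zero overconvergent
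eigensymbol with the eigenvalues of $f_\alpha$ \cite[Thm.~1, Thm.~3]{Bel}.
\item Up to a non-zero scalar, $L^\pm(z_\alpha,-)$ is the distribution of Lemma
\ref{lem:emerton} for a \emph{non-zero} map $\iota$ \cite[\S~4.1, Prop.~4.3]{Ding}. The
inducing character is the one written $\chi_{z_\alpha}\delta_B^{-1}$ there, for which
$\delta(p)/\alpha^2$ is a root of unity.
\end{itemize}

\begin{theorem}\label{thm:comp}
(1) The distributions $L^\pm(z_\alpha,-)$ and $\sL^\pm(z_\alpha,-)$ are non-zero on every
disc in $\Z_p^\times$.

(2) After shrinking $\cV$ around $z_\alpha$, there are $u^\pm\in\co(\cV)^\times$ such that
$L^\pm=u^\pm\sL^\pm$ on $\cV\times\cW$.
\end{theorem}
\begin{proof}
(1) By Lemmas \ref{lem:stevens} and \ref{lem:emerton}, each distribution is the
restriction of $[-1]_*\Phi\{0,\infty\}$ for a non-zero symbol $\Phi$. By Lemma
\ref{lem:weil}, $\Phi$ is not a boundary symbol. Apply Proposition \ref{prop:support}.

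(2) Polynomials are dense among the locally analytic functions on $\Z_p^\times$. So by
(1) there is a character $w:t\mapsto t^m$ with $\sL^\pm(z_\alpha,w)\neq0$. The function
\[
\sL^\pm(-,w)\,L^\pm-L^\pm(-,w)\,\sL^\pm
\]
vanishes on $\{z'\}\times\cW$ for a Zariski-dense set of points $z'$, so it is zero.
Shrink $\cV$ so that $\sL^\pm(-,w)$ is a unit, and put $u^\pm:=L^\pm(-,w)/\sL^\pm(-,w)$.
Then $L^\pm=u^\pm\sL^\pm$. Since $L^\pm(z_\alpha,-)\neq0$, we have $u^\pm(z_\alpha)\neq0$.
After shrinking again, $u^\pm$ is a unit.
\end{proof}

The secondary $p$-adic $L$-functions are the successive derivatives along the
eigencurve at $z_\alpha$. By Leibniz's rule, those of Ding and those of Bella\"iche
therefore span the same flag.

\begin{remark}\label{rem:limit}
Theorem \ref{thm:comp} (1) shows that a critical $p$-adic $L$-function is non-zero on at
least one component of $\cW$ of each parity. For $p=3$ this covers every component. In
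general, vanishing on one component is a relation
\[
\sum_{\zeta^{p-1}=1}\zeta^i\,[\zeta]_*\Phi\{0,\infty\}=0 .
\]
Theorem \ref{thm:main} covers changes of variable by $\SL_2(\Q)$, because
$g\cdot\Phi(D)=(g\Phi)(gD)$. It does not cover $[\zeta]_*$ for $\zeta\neq\pm1$. The sets
$\Q^\times$ and $\zeta\Q^\times$ are disjoint, so there is no point of $\Z_p^\times$ at which
Lemma \ref{lem:hom} applies to all the terms at once. The same difficulty appears in the
joint surjectivity conjecture of \cite{HY}. We leave this case open.
\end{remark}

\end{document}
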